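\documentclass{amsart}

\usepackage{amssymb}
\usepackage{microtype}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mo}{\mathfrak{o}}
\newcommand{\mn}{\mathfrak{n}}
\newcommand{\ma}{\mathfrak{a}}
\newcommand{\md}{\mathfrak{d}}
\newcommand{\mpr}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
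\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem*{question}{Question}

\begin{document}

\title{Siegel's mean value theorem for the ideals of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Siegel's mean value formula for the ideal lattices of an arbitrary number field, with a power saving in the discriminant that is uniform in the degree and in the convex body. It follows that ideal lattices attain the Minkowski--Hlawka bound once the root discriminant exceeds an absolute constant. We also obtain the law of small first minima, and we show that in every field of large degree almost all ideal lattices have their successive minima within a factor $\sqrt{e}+o(1)$ of the Gaussian heuristic. The proofs combine the recently established zero-free half-plane for Dedekind zeta functions with convex geometry.
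\end{abstract}

\maketitle

\section{Introduction}

The geometry of numbers has two classical sources of lattices. Minkowski found the first one in the ideals of a number field, and his convex body theorem applies to each of them. The second source is chance: Hlawka~\cite{Hl} produced lattices avoiding a given body by an averaging argument, which Siegel~\cite{S} turned into an exact formula. Throughout, a \emph{convex body} is a compact convex set with nonempty interior that is symmetric about the origin, and $n_\Lambda(\cC)$ denotes the number of nonzero points of a lattice $\Lambda$ in a set $\cC$.

\begin{theorem}[Siegel~\cite{S}]\label{siegel}
Let $d\geq 2$, and let $\cC\subset\RR^d$ be a convex body. The mean of $n_\Lambda(\cC)$ over all lattices $\Lambda$ of covolume $1$, with respect to the invariant probability measure, equals $\vol(\cC)$.
\end{theorem}

This paper concerns the extent to which lattices of the first kind behave like those of the second. Let $k$ be a number field of degree $d\geq 2$, with ring of integers $\mo$, different $\md$, absolute discriminant $D$ and class number $h$. Let $\kappa$ be the residue of $\zeta_k(s)$ at $s=1$, and let $\Sigma$ be the set of embeddings $k\hookrightarrow\CC$. We write
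\[k_\RR:=\bigl\{(z_\sigma)\in\CC^\Sigma:z_{\ov\sigma}=\ov{z_\sigma}\bigr\},\qquad
\|z\|^2:=\sum_{\sigma\in\Sigma}|z_\sigma|^2,\qquad \N(z):=\prod_{\sigma\in\Sigma}|z_\sigma|.\]
In this Euclidean space a fractional ideal $\mn$ is a lattice of covolume $D^{1/2}\N\mn$. A \emph{box} is a convex body given by inequalities $|z_\sigma|\leq B_\sigma$ with $B_{\ov\sigma}=B_\sigma>0$.

Let $X$ be the set of \emph{ideal lattices}, that is, of lattices $a\mn$ of covolume $1$ with $a\in k_\RR^\times$ and $\mn$ a fractional ideal. It is the disjoint union of $h$ subsets $X_c$, indexed by the ideal class $c$ of $\mn$. By Dirichlet's unit theorem, each $X_c$ is a compact orbit of the group $\{a\in k_\RR:\N(a)=1\}$, so it carries a unique invariant probability measure $\PP_c$. Let $\PP$ be the average of these $h$ measures, and let $\EE_c$ and $\EE$ be the corresponding means. Counting the points of an ideal lattice in a box is the same as counting the elements of $k$ with prescribed bounds at all places. For an individual lattice the following is known.

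\begin{theorem}[{\cite[Th.~1 \& Cor.~1]{FHM}}]\label{worst}
For every $\Lambda\in X$ and every box $\cB$,
\[2^{-d}\vol(\cB)\leq|\Lambda\cap\cB|\ll_d D^{1/2}+\vol(\cB).\]
\end{theorem}

The lower bound is due to Blichfeldt and van der Corput, and the upper bound to Fraczyk, Harcos and Maga. Together they determine the order of magnitude when $\vol(\cB)\geq D^{1/2}$. Our main result is an asymptotic formula on average, which holds for every convex body and for volumes almost as small as $D^{-1/2}$. Here and below, implied constants are absolute unless a dependence is indicated, and $C_\eps$ denotes a constant depending only on $\eps$, not necessarily the same at each occurrence.

\begin{theorem}\label{main}
Let $\cC\subset k_\RR$ be a convex body of volume $V$, let $c$ be an ideal class, and let $\eps>0$. Then
\begin{align}
\label{main1}\bigl|\EE\,n_\Lambda(\cC)-V\bigr|&\leq C_\eps^d\,D^{-\frac{1}{100}+\eps}\,V^{\frac{49}{50}},\\
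\label{main2}\bigl|\EE_c\,n_\Lambda(\cC)-V\bigr|&\leq C_\eps^d\,h\,D^{-\frac{1}{100}+\eps}\,V^{\frac{49}{50}},\\
\label{main3}\EE\,n_\Lambda(\cC)&\ll V\log D.
\end{align}
\end{theorem}

For fixed $d$, the bound \eqref{main1} is an asymptotic formula as soon as $V\geq D^{-1/2+\eps}$. This range is optimal: a nonzero point $v$ of an ideal lattice has $\N(v)\geq D^{-1/2}$, so a box with $\prod_\sigma B_\sigma<D^{-1/2}$ contains none. For varying $d$, we fix an absolute constant $R>1$ such that, with a suitable $\eps$,
\begin{equation}\label{R}
C_\eps^d\,D^{-\frac{1}{100}+\eps}\leq D^{-\frac{1}{101}}\qquad\text{whenever}\qquad D\geq R^d.
\end{equation}
Formulae of this type were obtained by Einsiedler, Lindenstrauss, Michel and Venkatesh~\cite{ELMV} for cubic fields, and by Gargava and Viazovska~\cite{GV} for balls in cyclotomic fields. We compare these works with ours in Section~\ref{sect4}.

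Our first application is that the Minkowski--Hlawka theorem, with its classical constant $2\zeta(d)$ up to a small error, holds within the ideals of any one field of large root discriminant.

\begin{corollary}\label{hlawka}
Assume that $D\geq R^d$. Let $\cC\subset k_\RR$ be a convex body invariant under a group of $w$ roots of unity in $k$; one can always take $w=2$. If
\[\vol(\cC)\leq w\,\zeta(d)\bigl(1-4D^{-\frac{1}{101}}\bigr),\]
then $\Lambda\cap\cC=\{0\}$ for some $\Lambda\in X$.
\end{corollary}

Let $\lambda_1\leq\dotsb\leq\lambda_d$ be the Euclidean successive minima of $\Lambda$. For an ideal rescaled to covolume $1$, \cite[Cor.~4]{FHM} confines them between $D^{-1/(2d)}$ and $D^{1/(2d)}$, up to constants. We can bound how often each part of this range occurs.

\begin{corollary}\label{tails}
For $\eps>0$ and $1\leq t\leq D^{\frac{1}{2d}-\eps}$ we have
\[\PP\bigl(\lambda_1\leq t^{-1}\ \text{or}\ \lambda_d\geq t\bigr)\ll_{d,\eps}t^{-d}.\]
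\end{corollary}

For the first minimum there is an asymptotic law. Let $\ell$ be the minimum of $\max_\sigma|\sigma(x)|$ over $x\in\mo\setminus\ZZ$.

\begin{theorem}\label{law}
Let $\cC\subset k_\RR$ be a box, or a ball centered at the origin, of volume $V\leq 1$. Then
\[\PP\bigl(\Lambda\cap\cC\neq\{0\}\bigr)=\frac{V}{2\zeta(d)}
\Bigl(1+O_{d,\eps}\Bigl(D^\eps\bigl(V^{\frac1d}+\ell^{-1}+(VD^{\frac12})^{-\frac{1}{50}}\bigr)\Bigr)\Bigr).\]
\end{theorem}

If $\QQ$ is the only proper subfield of $k$, then every $x\in\mo\setminus\ZZ$ generates $k$, whence $(2\ell)^{d(d-1)}\geq D$. For such fields Theorem~\ref{law} saves a power of $D$ throughout the range $D^{-1/2+\eps}\leq V\leq D^{-\eps}$, and it shows that the exponent of $t$ in Corollary~\ref{tails} is sharp. Some dependence on $\ell$ is unavoidable: if $\sqrt{-1}\in k$, then short vectors occur in fours instead of pairs.

Uniformity in the degree leads to a description of the typical ideal lattice that needs no assumption on the discriminant, the signature or the Galois group. Put $\rho:=\sqrt{d/(2\pi e)}$. As $d\to\infty$, this is asymptotic to the radius of the ball of volume $1$.

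\begin{theorem}\label{large}
For every $0<\eps<1/2$ there are $\delta>0$ and $d_0$ with the following property. If $k$ is any number field of degree $d\geq d_0$, then every $\Lambda\in X$ outside a set of measure $e^{-\delta d}$ satisfies:
\begin{enumerate}[\indent\upshape(a)]
\item $(1-\eps)\rho\leq\lambda_1\leq\lambda_d\leq(1+\eps)\sqrt{e}\,\rho$;
\item $(1-\eps)\rho\leq\dist(y,\Lambda)\leq(1+\eps)\rho$ for all $y\in k_\RR/\Lambda$ outside a set of volume $e^{-\delta d}$;
\item $\dist(y,\Lambda)\leq 2(1+\eps)\rho$ for all $y\in k_\RR$.
\end{enumerate}
If $h\leq D^\delta$, then the same holds in each $X_c$ with respect to $\PP_c$.
\end{theorem}

Part (b) is optimal, since its lower bound holds for every lattice of covolume $1$. Part (c) bears on the Euclidean minimum
\[M(\mn):=\sup_{y\in k_\RR}\ \inf_{x\in\mn}\ \frac{\N(y-x)}{\N\mn},\]
which depends only on the class of $\mn$. Bayer-Fluckiger~\cite{BF} proved $M(\mo)\leq 2^{-d}D$ for every number field. For totally real fields, the bound $2^{-d}D^{1/2}$ is the one in Minkowski's conjecture on products of linear forms (cf.~\cite{Mc}).

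\begin{corollary}\label{euclid}
There is an absolute constant $\delta>0$ such that, in every number field of sufficiently large degree,
\[M(\mn)\leq(0.49)^dD^{1/2}\]
holds for all but at most $e^{-\delta d}h$ ideal classes. It holds for all classes if $h\leq D^\delta$.
\end{corollary}

The deep input of the paper is not ours. It is the quasi-Riemann hypothesis, which was proved by OpenAI~\cite{O1,O2} for the finite order Hecke $L$-functions of $\QQ(\sqrt{-3})$, and then extended to all number fields in \cite{Ax} and by Liu~\cite{Li}. We need only the following form.

\begin{theorem}[\cite{Ax,Li}]\label{qrh}
The Dedekind zeta function of a number field has no zeros with $\re(s)>11/12$.
\end{theorem}

Any absolute constant smaller than $1$ would serve in place of $11/12$, with other numerical exponents in our results. We have not optimized these exponents.

Theorem~\ref{main} is reduced to a count of ideals by Hecke's unfolding, and a symmetrization argument removes the dependence on the shape of $\cC$. Let $I(x)$ be the number of nonzero integral ideals of norm at most $x$, and let $I_c(x)$ count those in the class $c$. A general convex body provides no smoothing, so we need these sharp counts with an exponent independent of $d$.

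\begin{theorem}\label{ideals}
For all $x>0$ and $\eps>0$, and for every ideal class $c$,
\begin{equation}\label{count}
\Bigl|I_c(x)-\frac{\kappa x}{h}\Bigr|+|I(x)-\kappa x|\leq C_\eps^d\,D^\eps\,\kappa\,x^{\frac{49}{50}}.
\end{equation}
Moreover, $I(x)\ll\kappa x\log D$.
\end{theorem}

For fixed $d$, this follows from Theorem~\ref{qrh} by Littlewood's method \cite[Ch.~XIV]{Ti}. Applied directly, that method bounds $\zeta_k(s)$ by a small power of the analytic conductor $D(|\im s|+2)^d$, and the saving in the sharp count then deteriorates with $d$. We remove $d$ from the exponent by comparing a short sum over prime ideals with its value on the real axis.

Our results fall short of the two statements that one would most like to have. One is the equidistribution of $X$ in the space of lattices with a power saving for all smooth test functions, when $k$ has no small subfields other than $\QQ$. We obtain such a saving only for lattice point counts. The other is the Gaussian heuristic with its exact constant, which Theorem~\ref{large}(a) misses by the factor $\sqrt e$.

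\begin{question}
Is it true, unconditionally and for every sequence of number fields with $d\to\infty$, that $\lambda_1/\rho$ and $\lambda_d/\rho$ tend to $1$ in probability?
\end{question}

\section{Non-archimedean estimates}

This section is devoted to Theorem~\ref{ideals}. We use Minkowski's bounds $D\geq 3$ and $d\ll\log D$ without further comment, and we write $s=u+it$ with $u,t\in\RR$.

Let $\chi$ be a character of the class group, and put $e_\chi:=1$ if $\chi$ is trivial, $e_\chi:=0$ otherwise. The zeta function of the Hilbert class field of $k$ is $\prod_\chi L(s,\chi)$. The factors are holomorphic away from $s=1$, and none of them vanishes at $s=1$. Hence Theorem~\ref{qrh} shows that $L(s,\chi)\neq 0$ for $u>11/12$. Put
\[\cL(t):=\log D+d\log(|t|+2).\]
By \cite[Lemmas~5.4 \& 5.6]{LO}, the function $L(s,\chi)$ has $O(\cL(t))$ nontrivial zeros $z$ with $|\im z-t|\leq 1$. Moreover, for $1/2\leq u\leq 3$, the left hand side of \eqref{crude} below equals the sum of $(s-z)^{-1}$ over these zeros, up to an error $O(\cL(t))$. Since $23/25>11/12$, it follows that
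\begin{equation}\label{crude}
\frac{L'}{L}(s,\chi)+\frac{e_\chi}{s-1}\ll\cL(t),\qquad\frac{23}{25}\leq u\leq 3.
\end{equation}
Further to the right, the degree can be separated from the height.

\begin{proposition}\label{logder}
For $\eps>0$ and $39/40\leq u\leq 3/2$ we have
\[\Bigl|\frac{L'}{L}(s,\chi)+\frac{e_\chi}{s-1}\Bigr|\leq\eps\log\bigl(D(|t|+2)\bigr)+O_\eps(d).\]
\end{proposition}

\begin{proof}
For $Y\geq 1$, and for $s\neq 1$ with $37/38\leq u\leq 3/2$, consider
\[S(s,\chi):=\sum_{\mpr}\sum_{j\geq 1}\frac{\chi(\mpr)^j\log\N\mpr}{\N\mpr^{js}}\,e^{-\N\mpr^j/Y}
=\frac{1}{2\pi i}\int_{(1)}-\frac{L'}{L}(s+z,\chi)\,\Gamma(z)\,Y^z\,dz.\]
We move the contour to $\re z=23/25-u$, which lies between $-0.6$ and $-0.05$. By \eqref{crude} and the exponential decay of the gamma function,
\begin{equation}\label{explicit}
S(s,\chi)=-\frac{L'}{L}(s,\chi)+e_\chi\Gamma(1-s)Y^{1-s}+O\bigl(\cL(t)\,Y^{\frac{23}{25}-u}\bigr).
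\end{equation}

Now fix $s$ as in the proposition. By continuity we may assume $s\neq 1$. Write $\cL:=\cL(t)$ and choose $Y:=\cL^{19}$. The error term in \eqref{explicit} is then bounded, because $19(39/40-23/25)>1$. The derivative of $z\mapsto\Gamma(1+z)Y^z$ is $O(Y^{1/40}\log 2Y)$ in the strip $-1/2\leq\re z\leq 1/40$, and so
\[\Gamma(1-s)Y^{1-s}+\frac{1}{s-1}=\frac{\Gamma(2-s)Y^{1-s}-1}{1-s}\ll Y^{\frac{1}{40}}\log 2Y\ll\cL^{\frac12}.\]
Estimating $S(s,\chi)$ termwise by the sum for the trivial character $\chi_0$, we obtain
\begin{equation}\label{majorant}
\frac{L'}{L}(s,\chi)+\frac{e_\chi}{s-1}\ll S\bigl(\tfrac{39}{40},\chi_0\bigr)+\cL^{\frac12}.
\end{equation}

Next we apply \eqref{explicit} at the real point $37/38$, keeping the same $Y$. Since $Y^{1/38}=\cL^{1/2}$ and $\cL(0)\ll\log D$, the bound \eqref{crude} gives
\[S\bigl(\tfrac{37}{38},\chi_0\bigr)\ll\log D+\cL^{\frac12}.\]
Let $Z\geq 1$. The terms of $S(39/40,\chi_0)$ with $\N\mpr^j\leq Z$ contribute $O(dZ)$ by Chebyshev's estimate. Each remaining term is at most $Z^{-1/760}$ times the corresponding term of $S(37/38,\chi_0)$. The right hand side of \eqref{majorant} is therefore
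\[\ll dZ+Z^{-\frac{1}{760}}\log D+\cL^{\frac12}.\]
Finally, $\cL\leq d\log(D(|t|+2))$, whence $\cL^{1/2}\leq dZ+Z^{-1}\log(D(|t|+2))$. The proposition follows on taking $Z$ large in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ideals}]
We may assume that $\eps\leq 1/400$. The Euler product shows that $|\log L(3/2+it,\chi)|\leq d\log\zeta(3/2)$. Proposition~\ref{logder} bounds the logarithmic derivative of $(s-1)^{e_\chi}L(s,\chi)$, and we integrate it along horizontal segments. For $39/40\leq u\leq 3/2$ and $|s-1|\geq 1/40$, this yields
\begin{equation}\label{lindelof}
|L(s,\chi)|\leq C_\eps^d\bigl(D(|t|+2)\bigr)^\eps.
\end{equation}
On the real axis, it yields
\begin{equation}\label{residue}
\kappa^{-1}\leq C_\eps^dD^\eps\qquad\text{and}\qquad\zeta_k\Bigl(1+\frac{1}{2\log D}\Bigr)\ll\kappa\log D.
\end{equation}

Both claims of the theorem are trivial for $x<1$, so let $x\geq 1$. The partial zeta function $\zeta_c(s):=h^{-1}\sum_\chi\ov\chi(c)L(s,\chi)$ also satisfies \eqref{lindelof}. By Mellin inversion and a contour shift, we have for every $\xi>0$
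\[J(\xi):=\int_0^\xi I_c(\xi')\,d\xi'=\frac{\kappa\xi^2}{2h}+\frac{1}{2\pi i}\int_{(39/40)}\zeta_c(s)\,\frac{\xi^{s+1}}{s(s+1)}\,ds.\]
Put $y:=x^{49/50}/2$. As $I_c$ is non-decreasing, $I_c(x)$ lies between the two quotients $\pm(J(x\pm y)-J(x))/y$. On the line of integration,
\[\frac{(x\pm y)^{s+1}-x^{s+1}}{y\,s(s+1)}\ll x^{\frac{39}{40}}\min\Bigl(\frac{1}{|s|},\frac{x}{|s|^2}\Bigr)
\leq\frac{x^{\frac{39}{40}+2\eps}}{|s|^{1+2\eps}}.\]
Since $39/40+2\eps\leq 49/50$, we conclude that
\[I_c(x)=\frac{\kappa x}{h}+O\bigl((\kappa+C_\eps^dD^\eps)\,x^{\frac{49}{50}}\bigr).\]
The same argument applies to $I(x)$, with $\zeta_k$ in place of $\zeta_c$. The first bound in \eqref{residue} now gives \eqref{count}, after renaming $\eps$.

As $d\ll\log D$, it follows from \eqref{count} that $I(x)\leq 2\kappa x$ for $x\geq D^A$, where $A$ is a large absolute constant. For $x\leq D^A$ we take $u:=1+1/(2\log D)$, and then $I(x)\leq x^u\zeta_k(u)\ll\kappa x\log D$ by \eqref{residue}. This proves Theorem~\ref{ideals}.
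\end{proof}

\section{Archimedean estimates}

We now deduce Theorems~\ref{main}--\ref{large} and their corollaries. For $t>0$, let $G_t:=\{v\in k_\RR:\N(v)=t\}$. As $dv/\N(v)$ is a Haar measure on $k_\RR^\times$, there is a Haar measure $\nu$ on $G_1$ whose translates to the cosets $G_t$, also denoted by $\nu$, satisfy
\begin{equation}\label{polar}
\int_{k_\RR}f(v)\,dv=\int_0^\infty\int_{G_t}f\,d\nu\,dt.
\end{equation}
We begin with Hecke's unfolding, in a form that allows the test function to depend on the lattice.

\begin{proposition}\label{unfold}
For every ideal class $c$ and every nonnegative measurable function $F$,
\[\EE_c\sum_{v\in\Lambda\setminus\{0\}}F(\Lambda,v)=\frac{h}{\kappa D^{1/2}}\sum_{\substack{\ma\subset\mo\\\ma\in c^{-1}}}\
\int_{G_{\N\ma/\sqrt D}}F(v\ma^{-1},v)\,d\nu(v).\]
The same holds for $\EE$, with the factor $h$ omitted and $\ma$ running through all nonzero integral ideals.
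\end{proposition}

\begin{proof}
Let $\Lambda=a\mn\in X_c$, and let $v=ax$ with $x\in\mn\setminus\{0\}$. Then $\ma:=x\mn^{-1}$ is an integral ideal in $c^{-1}$, and $\Lambda=v\ma^{-1}$. The condition on the covolume reads $\N(v)=t$, where $t:=\N\ma/\sqrt D$. This gives a bijection between the pairs $(\Lambda,v)$ on the left and the pairs $(\ma,v)$ on the right. For fixed $\ma$, the map $v\mapsto v\ma^{-1}$ identifies $G_t/\mo^\times$ with $X_c$, and it commutes with the action of $G_1$. So the formula holds with the constant $1/\nu(G_1/\mo^\times)$ in front of the sum.

By \eqref{polar}, $\nu(G_1/\mo^\times)$ is the volume of a fundamental domain for $\mo^\times$ in $\{v:0<\N(v)\leq 1\}$. This volume equals $\kappa D^{1/2}/h$ by the class number formula. The statement for $\EE$ follows by averaging over $c$.
\end{proof}

The error term in Theorem~\ref{ideals} is relatively large for ideals of small norm. The next estimate shows that a convex body cannot be concentrated on vectors of small norm. Its proof combines Steiner symmetrization with an argument going back to Lozanovskii~\cite{Lo}.

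\begin{proposition}\label{convex}
There is an absolute constant $C$ such that every convex body $\cC\subset k_\RR$ satisfies
\[\int_\cC\N(v)^{-\frac{1}{50}}\,dv\leq C^d\vol(\cC)^{\frac{49}{50}}.\]
\end{proposition}

\begin{proof}
We introduce orthonormal coordinates $x_1,\dotsc,x_d$, namely $v_\sigma$ for each real embedding, and $\sqrt2\re v_\sigma$, $\sqrt2\im v_\sigma$ for each pair of complex embeddings. Then $\N(v)\geq\prod_i|x_i|$, so it suffices to bound the integral of $\prod_i|x_i|^{-1/50}$.

Steiner symmetrization in a coordinate direction preserves convexity, volume, and any symmetry in the other coordinate hyperplanes. It does not decrease our integral, because the integrand is decreasing in each $|x_i|$. We may therefore assume that $\cC$ is invariant under all sign changes of the coordinates.

Let $b\in\cC$ be a point with positive coordinates at which $\prod_i|x_i|$ is maximal. Then $\cC$ contains $\prod_i[-b_i,b_i]$, so $\prod_i b_i\leq\vol(\cC)$. For $x\in\cC$, the derivative of $\sum_i\log x_i$ at $b$ in the direction of $(|x_i|-b_i)_i$ is at most $0$. This says that $\sum_i|x_i|/b_i\leq d$. Consequently
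\[\int_\cC\prod_i|x_i|^{-\frac{1}{50}}\,dx\leq e^d\prod_i\int_\RR|x|^{-\frac{1}{50}}e^{-|x|/b_i}\,dx
=\bigl(2e\,\Gamma(\tfrac{49}{50})\bigr)^d\prod_ib_i^{\frac{49}{50}},\]
and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $g\in G_1$, let $\tau(g)$ be the largest $t$ such that $t^{1/d}g\in\cC$. By \eqref{polar},
\[\int_{G_1}\tau\,d\nu=V\qquad\text{and}\qquad\int_{G_1}\tau^{\frac{49}{50}}\,d\nu=\frac{49}{50}\int_\cC\N(v)^{-\frac{1}{50}}\,dv.\]
Proposition~\ref{unfold}, applied to the indicator function of $\cC$, gives
\[\EE\,n_\Lambda(\cC)=\frac{1}{\kappa D^{1/2}}\int_{G_1}I(D^{1/2}\tau)\,d\nu,\qquad
\EE_c\,n_\Lambda(\cC)=\frac{h}{\kappa D^{1/2}}\int_{G_1}I_{c^{-1}}(D^{1/2}\tau)\,d\nu.\]
We insert \eqref{count} into these identities. The main terms contribute $V$, and Proposition~\ref{convex} bounds the error terms as claimed in \eqref{main1} and \eqref{main2}. Inserting $I(x)\ll\kappa x\log D$ instead gives \eqref{main3}.
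\end{proof}

Let $n^*_\Lambda(\cC)$ be the number of primitive vectors of $\Lambda$ in $\cC$. By M\"obius inversion, $n^*_\Lambda(\cC)=\sum_{m\geq 1}\mu(m)\,n_\Lambda(m^{-1}\cC)$. Since $\zeta(49d/50)\leq 2$, the estimate \eqref{main1} implies, with the same constant $C_\eps$,
\begin{equation}\label{primitive}
\Bigl|\EE\,n^*_\Lambda(\cC)-\frac{V}{\zeta(d)}\Bigr|\leq 2C_\eps^d\,D^{-\frac{1}{100}+\eps}\,V^{\frac{49}{50}}.
\end{equation}

We shall also use duality. Let $\Lambda^\vee$ be the dual of a lattice $\Lambda\subset k_\RR$ with respect to the trace form. It differs from the Euclidean dual by coordinatewise complex conjugation, which is an isometry. We have $(a\mn)^\vee=a^{-1}\mn^{-1}\md^{-1}$, so the map $\Lambda\mapsto\Lambda^\vee$ preserves $\PP$ and permutes the measures $\PP_c$.

\begin{proof}[Proof of Corollary~\ref{hlawka}]
Put $V:=\vol(\cC)$, so that $V^{49/50}<2w$. Then \eqref{R} and \eqref{primitive} give $\EE\,n^*_\Lambda(\cC)<w$. The roots of unity act freely on the primitive vectors of $\Lambda$ in $\cC$, so $n^*_\Lambda(\cC)$ is a multiple of $w$. Hence it vanishes for some $\Lambda\in X$, and for this lattice $\Lambda\cap\cC=\{0\}$.
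\end{proof}

\begin{proof}[Proof of Corollary~\ref{tails}]
Banaszczyk's transference theorem~\cite{Ba} states that $\lambda_d(\Lambda)\lambda_1(\Lambda^\vee)\leq d$. So in the event under consideration, $\Lambda$ or $\Lambda^\vee$ has a nonzero point in the ball of radius $d/t$. The volume of this ball is $V\asymp_d t^{-d}\geq D^{-1/2+d\eps}$. By \eqref{main1}, applied with $\eps/50$ in place of $\eps$, the mean number of such points is $\ll_{d,\eps}V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{law}]
In this proof, implied constants may depend on $d$ and $\eps$, and $\eps$ may change from line to line. Put $T:=\min(V^{-1/d},\ell/2)$. If $T<1$ or $VD^{1/2}<1$, then the theorem claims only an upper bound, which follows from \eqref{main1}. So we assume $T\geq 1$ and $VD^{1/2}\geq 1$.

Choose a box $\cB\supset\cC$ of volume $\asymp V$, with radii $B_\sigma$. If $\Lambda\cap\cC$ spans a line, then $n^*_\Lambda(\cC)=2$. If it contains two linearly independent vectors, then their integral combinations show that $|\Lambda\cap T\cB|\gg T^2$. Hence
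\begin{equation}\label{defect}
0\leq\EE\,n^*_\Lambda(\cC)-2\,\PP\bigl(\Lambda\cap\cC\neq\{0\}\bigr)\ll T^{-2}\,\EE\bigl(n_\Lambda(\cB)\,|\Lambda\cap T\cB|\bigr).
\end{equation}
In view of \eqref{primitive}, it remains to prove that the last mean is $\ll D^\eps VT$.

Let $\cU$ be the box with all radii equal to $1$. For any box $\cD$, let $\cD^{-1}$ be the box with the reciprocal radii. Fix a nonnegative Schwartz function that is at least $1$ on $\cU$ and has Fourier transform supported in $\cU$. Poisson summation, applied to rescalings of this function, shows for every lattice $\Omega\subset k_\RR$ that
\begin{equation}\label{poisson}
|\Omega\cap\cD|\ll\frac{\vol(\cD)}{\covol(\Omega)}\,|\Omega^\vee\cap\cD^{-1}|.
\end{equation}
We take $\Omega=\Lambda$ and $\cD=T\cB$. Since $T^dV\leq 1$, and $\EE\,n_\Lambda(\cB)\ll D^\eps V$ by \eqref{main3}, we obtain
\begin{equation}\label{pairs}
\EE\bigl(n_\Lambda(\cB)\,|\Lambda\cap T\cB|\bigr)\ll D^\eps V+T^dV\,\EE\bigl(n_\Lambda(\cB)\,n_{\Lambda^\vee}((T\cB)^{-1})\bigr).
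\end{equation}

We evaluate the mean on the right by Proposition~\ref{unfold}. If $\Lambda=v\ma^{-1}$, then the nonzero vectors of $\Lambda^\vee$ are the quotients $b/v$ with $b\in\ma\md^{-1}\setminus\{0\}$. Equivalently, $b$ is a nonzero element of $\md^{-1}$ and $\ma$ divides $b\md$. The conditions $v\in\cB$ and $b/v\in(T\cB)^{-1}$ read
\[T|\sigma(b)|\leq\frac{|v_\sigma|}{B_\sigma}\leq 1,\qquad\sigma\in\Sigma.\]
In particular $b\in T^{-1}\cU$. The integral ideal $b\md$ therefore has norm at most $D$, which leaves $O(D^\eps)$ possibilities for $\ma$ once $b$ is given. The numbers $T|\sigma(b)|$ are at most $1$ and have product at least $1/D$, so each of them is at least $1/D$. For given $b$ and $\ma$, the admissible $v$ thus form a set of $\nu$-measure $O((\log D)^d)$. Using \eqref{residue}, and then \eqref{poisson} with $\Omega=\md^{-1}$, we find
\[\EE\bigl(n_\Lambda(\cB)\,n_{\Lambda^\vee}((T\cB)^{-1})\bigr)\ll D^{\eps-\frac12}\,|\md^{-1}\cap T^{-1}\cU|\ll D^\eps T^{-d}\,|\mo\cap T\cU|.\]
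As $T<\ell$, the set $\mo\cap T\cU$ consists of $O(T)$ rational integers. So \eqref{pairs} is $\ll D^\eps VT$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
Put $\eta:=\eps^2/400$. We take $\delta$ small and $d$ large in terms of $\eps$, and $o(1)$ refers to $d\to\infty$. Let $\EE'$ be either $\EE$ or, if $h\leq D^\delta$, one of the means $\EE_c$. We claim that every convex body $\cC$ of volume $V$ satisfies
\begin{equation}\label{upper}
\EE'\,n_\Lambda(\cC)\leq e^{\eta d}\bigl(V+V^{\frac{49}{50}}\bigr).
\end{equation}
For $D\geq R^d$, this follows from \eqref{main1}, \eqref{main2} and \eqref{R}. For $D<R^d$, the bound \eqref{main3} gives $\EE\,n_\Lambda(\cC)\ll dV$, and in the second case we use $\EE_c\,n_\Lambda(\cC)\leq h\,\EE\,n_\Lambda(\cC)$ with $h\leq R^{\delta d}$. By duality, \eqref{upper} also holds with $\Lambda^\vee$ in place of $\Lambda$.

Let $f:k_\RR\to[0,1]$ be continuous, integrable, radial and radially non-increasing. We apply \eqref{upper} to the balls $\{f\geq\xi\}$ and integrate over $0<\xi<1$. By Jensen's inequality,
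\begin{equation}\label{radial}
\EE'\sum_{v\in\Lambda\setminus\{0\}}f(v)\leq e^{\eta d}\biggl(\int f+\Bigl(\int f\Bigr)^{\frac{49}{50}}\biggr),
\end{equation}
and likewise for $\Lambda^\vee$.

Put $r:=(1+\eps)^{1/3}$, and let $\cD$ be the centered ball of volume $1$. Its radius is $(1+o(1))\rho$, so the ball of radius $(1-\eps)\rho$ has volume $(1-\eps+o(1))^d$. We apply \eqref{upper} to the latter ball. We apply \eqref{radial} to the functions $e^{-\pi r^2\|v\|^2}$ and $\vol(\cD\cap(\cD+v))$, whose integrals are $r^{-d}$ and $1$. By Markov's inequality, every $\Lambda$ outside a set of measure $O(e^{-\eta d})$ satisfies $\lambda_1\geq(1-\eps)\rho$ and
\begin{align}
\label{theta}\Theta:=\sum_{v\in\Lambda^\vee\setminus\{0\}}e^{-\pi r^2\|v\|^2}&\leq e^{-\eta d},\\
\label{overlap}\sum_{v\in\Lambda}\vol(\cD\cap(\cD+v))&\leq 2e^{2\eta d}.
\end{align}
We show that such a lattice has all the remaining properties.

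For the upper bound in (a), we use Gaussians in the manner of Banaszczyk~\cite{Ba}. Let $H$ be any hyperplane through the origin. Write $v=v'+v''$ with $v'\in H$ and $v''\perp H$, and put $Q(v):=r^{-2}\|v'\|^2+r^{-4}\|v''\|^2$. Three applications of Poisson summation give
\begin{gather*}
\sum_{v\in\Lambda}e^{-\pi Q(v)}\geq r^{d+1},\qquad\qquad
\sum_{v\in\Lambda\cap H}e^{-\pi Q(v)}\leq\sum_{v\in\Lambda}e^{-\pi\|v\|^2/r^2}=r^d(1+\Theta),\\
\sum_{\substack{v\in\Lambda\\Q(v)>r^2d/(2\pi)}}e^{-\pi Q(v)}\leq e^{-(r^2-1)d/2}\sum_{v\in\Lambda}e^{-\pi Q(v)/r^2}
\leq r^{d+1}\bigl(r^2e^{1-r^2}\bigr)^{d/2}(1+\Theta).
\end{gather*}
Here $r>1$ and $r^2e^{1-r^2}<1$, while $\Theta=o(1)$. Hence there is $v\in\Lambda\setminus H$ with $Q(v)\leq r^2d/(2\pi)$, and then $\|v\|\leq r^3\sqrt{d/(2\pi)}=(1+\eps)\sqrt e\,\rho$. As $H$ was arbitrary, (a) follows.

We turn to (b). The points of $k_\RR/\Lambda$ within distance $(1-\eps)\rho$ of $\Lambda$ have volume at most $(1-\eps+o(1))^d$, which settles the lower bound. The function $y\mapsto|\Lambda\cap(y+\cD)|$ has mean $1$ on $k_\RR/\Lambda$, and its mean square is the left hand side of \eqref{overlap}. By the Cauchy--Schwarz inequality, its support has volume at least $e^{-2\eta d}/2$. On this support, the function $\phi(y):=\dist(y,\Lambda)$ is at most $(1+o(1))\rho$.

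Let $\gamma$ be the Gaussian measure on $k_\RR$ with density $r^{-d}e^{-\pi\|y\|^2/r^2}$. By \eqref{theta} and Poisson summation, its image in $k_\RR/\Lambda$ has density between $1/2$ and $2$. Let $m$ be the $\gamma$-mean of $\phi$. Since $\phi$ is $1$-Lipschitz, Gaussian concentration \cite[Ch.~2]{Le} gives $\gamma(|\phi-m|\geq\xi)\leq 2e^{-\pi\xi^2/r^2}$ for all $\xi>0$. In particular,
\begin{equation}\label{concentration}
\gamma\bigl(|\phi-m|\geq\eps\rho/3\bigr)\leq 2e^{-\eps^2d/100}=2e^{-4\eta d}.
\end{equation}
On the other hand, $\phi\leq(1+o(1))\rho$ on a set of $\gamma$-measure at least $e^{-2\eta d}/4$. This forces $m\leq(1+\eps/3+o(1))\rho$. Using \eqref{concentration} again, we see that $\phi\leq(1+\eps)\rho$ outside a subset of $k_\RR/\Lambda$ of volume at most $4e^{-4\eta d}$. This proves (b).

For (c) we use a standard observation (cf.~\cite{GMR}). The set $W:=\{y\in k_\RR/\Lambda:\phi(y)\leq(1+\eps)\rho\}$ has volume greater than $1/2$, so it meets $y-W$ for every $y$. Thus $W+W=k_\RR/\Lambda$, and (c) follows from the triangle inequality.
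\end{proof}

\begin{proof}[Proof of Corollary~\ref{euclid}]
We apply Theorem~\ref{large} with $\eps=1/100$. All but at most $e^{-\delta d}h$ of the sets $X_c$ contain a lattice $a\mn$ satisfying (c), and all of them do if $h\leq D^\delta$. For such a lattice and any $y\in k_\RR$, there is $x\in\mn$ with $\|a(y-x)\|\leq 2.02\rho$. By the inequality of arithmetic and geometric means,
\[\N(a)\,\N(y-x)\leq\Bigl(\frac{2.02\rho}{\sqrt d}\Bigr)^d=\Bigl(\frac{2.02}{\sqrt{2\pi e}}\Bigr)^d\leq(0.49)^d.\]
Since $\N(a)\,\N\mn\,D^{1/2}=1$, this is the claimed bound.
\end{proof}

\section{Connections to the work of Einsiedler et al.~\cite{ELMV} and Gargava--Viazovska~\cite{GV}}\label{sect4}

Taking Mellin transforms in Proposition~\ref{unfold} gives Hecke's formula, which expresses the mean of an Epstein zeta function over $X$ in terms of $\zeta_k$. The idea of combining this formula with a subconvex bound in order to compare $X$ with the space of all lattices is due to Einsiedler, Lindenstrauss, Michel and Venkatesh~\cite{ELMV}. They had such a bound in degree three, and they used measure rigidity to pass from lattice point counts to equidistribution. Equidistribution has since been proved in further cases, for instance for primitive totally real sextic fields~\cite{O3}.

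For a fixed degree and a fixed smooth test function, the analogue of \eqref{main1} follows directly from the method of \cite{ELMV} and Theorem~\ref{qrh}, and we claim no originality for that special case. What Propositions~\ref{logder} and~\ref{convex} add is the uniformity in the degree and in the body, on which Corollaries~\ref{hlawka} and~\ref{euclid} and Theorem~\ref{large} rest. Theorem~\ref{law} concerns events of polynomially small probability, which qualitative equidistribution does not detect. The divisor sum over $\md^{-1}$ in its proof is the one familiar from the Fourier expansion of Hilbert Eisenstein series, as in Siegel~\cite{S2}.

Gargava and Viazovska~\cite{GV} took up the mean value problem in growing degree. They treated balls in cyclotomic fields, where $\zeta_k$ is a product of Dirichlet $L$-functions and subconvexity is classical. The root discriminant of a cyclotomic field tends to infinity with its degree, so \eqref{R} applies to all but finitely many of these fields. Theorem~\ref{main} extends their asymptotic formula to all convex bodies and to all fields with $D\geq R^d$; we make no claim to improve their error term in the cyclotomic case. Theorem~\ref{large} covers the fields with $D<R^d$ as well. The space $X$, up to rotations, is also the source of random instances in the cryptographic reduction of de Boer, Ducas, Pellet-Mary and Wesolowski~\cite{BDPW}, and Theorem~\ref{large} describes the geometry of those instances.

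For modules of sufficiently large rank over $\mo$, higher moments of lattice point counts are available through Rogers' formula; see Gargava, Serban and Viazovska~\cite{GSV}. In rank one, the second moment is an average of $|L(1/2,\chi)|^2$ over Hecke characters $\chi$ of $k$ unramified at all finite places. The argument leading to \eqref{pairs} bounds such averages but does not evaluate them. This is the point at which our method stops short of the Question in the introduction.

\end{document}
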